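\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hyp}{\mathbb H^3}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\MES}{\mathrm{MES}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Global rigidity of the marked energy spectrum for $k$-surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The closed $k$-surfaces of a closed, negatively curved $3$-manifold are indexed by a set which does not depend on the metric. Their $p$-energies $\int H^p$ thus form a marked spectrum. We prove that, for every $p>0$ other than $1$, this spectrum determines the metric up to isometry. The case $p=2$ is that of the Willmore energy. Neither metric is assumed to be hyperbolic, and there is no hypothesis of pinching, closeness or genericity.

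We first recover from the spectrum the Jacobi operator along each closed geodesic, using $k$-surfaces which collapse onto it. We then show that these operators determine the metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
A $k$-surface is a locally strictly convex immersed surface of constant extrinsic curvature $k>0$. Labourie \cite{Lab97,Lab00} showed that, in a closed $3$-manifold of sectional curvature less than $-k$, these surfaces behave like the orbits of a geodesic flow. One may therefore ask for an analogue of the marked length spectrum conjecture \cite{BK}: do the energies of the closed $k$-surfaces determine the metric?

Alvarez--Lowe--Smith \cite{ALS1,ALS2}, following the work of Calegari--Marques--Neves \cite{CMN} on minimal surfaces, introduced the marked $p$-energy spectra of quasi-Fuchsian $k$-surfaces. They proved that these spectra characterize the hyperbolic metric among metrics of sectional curvature at least $-1$ and, for $p=0$, among those of sectional curvature at most $-1$. Their arguments rest on the extremality of the hyperbolic metric, and they single out the comparison of two metrics of variable curvature as a hard problem, even infinitesimally (see also \cite[\S 1.6]{ALLS}). Here we work with all closed $k$-surfaces, as Labourie does, and we prove rigidity for two arbitrary metrics.

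\subsection{Marked energy spectra for closed $k$-surfaces}
Let $(X,h_0)=\Hyp/\Pi$ be a closed, oriented hyperbolic $3$-manifold. By geometrization, every closed, oriented, negatively curved $3$-manifold is diffeomorphic to such an $X$. All metrics are smooth. For any negatively curved metric on $X$, the ideal boundary of $\tilde X$ is $\Pi$-equivariantly identified with $\CP$.

A \emph{$\Pi$-structure} on a surface is an atlas with values in $\CP$ and transition maps in $\Pi$. Let $\cP$ be the set of isomorphism classes of closed, connected surfaces of genus at least $2$ with a $\Pi$-structure. Let $h$ be a metric of sectional curvature less than $-k$. The endpoints of the outward normal rays of a closed $k$-surface define a $\Pi$-structure on it, and each $Y\in\cP$ arises from a unique closed $k$-surface $S_{k,h}(Y)$ \cite[Th\'eor\`emes A and D]{Lab00}. The \emph{marked $p$-energy spectrum} is the function on $\cP$ given by
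\[
\MES^p_{k,h}(Y):=\int_{S_{k,h}(Y)}H^p\,d\mathrm{Area}_h\ ,
\]
where $H$ is the mean of the principal curvatures.

\begin{theorem}[Global rigidity of the marked $p$-energy spectrum]\label{th.main}
Let $k>0$ and $p>0$, with $p\neq1$. Let $h_1$ and $h_2$ be metrics on $X$ of sectional curvature less than $-k$. Then
\[
\MES^p_{k,h_1}=\MES^p_{k,h_2}
\]
if and only if there is an isometry $(X,h_1)\to(X,h_2)$ homotopic to the identity.
\end{theorem}

\begin{remark}
The spectrum of \cite{ALS2} is the restriction of $\MES^p_{k,h}$ to quotients of quasidisks by quasi-Fuchsian groups. The surfaces that we use are not $\pi_1$-injective, so our theorem does not settle the rigidity of that restricted spectrum. Nor does it cover the exponents $0$ and $1$; see \S\ref{sss.questions}.
\end{remark}

\subsection{Marked Jacobi operators}
The \emph{Jacobi operator} of a unit vector $v$ is the symmetric endomorphism $R_v$ of $v^\perp$ such that $\langle R_ve,e\rangle$ is the sectional curvature of $v\wedge e$ for unit $e$. Let $\gamma\in\Pi$ be primitive. Parametrize its axis by arc length, and choose a parallel, oriented, orthonormal frame of its normal bundle. Then $\gamma$ acts with a translation length $\ell$ and a rotation angle $\tau$, and the Jacobi operator is a symmetric matrix $R(t)$. Two metrics have \emph{the same marked Jacobi operators} if, for every such $\gamma$, origins and frames can be chosen for which $\ell$, $\tau$ and $R(\cdot)$ coincide.

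The ``if'' part of Theorem \ref{th.main} is immediate. The converse is the conjunction of the next two results.

\begin{theorem}[Energies determine Jacobi operators]\label{th.A}
Under the hypotheses of Theorem \ref{th.main}, if $\MES^p_{k,h_1}=\MES^p_{k,h_2}$, then $h_1$ and $h_2$ have the same marked Jacobi operators.
\end{theorem}

\begin{theorem}[Rigidity of the marked Jacobi operators]\label{th.B}
Two negatively curved metrics on $X$ with the same marked Jacobi operators are isometric by a map homotopic to the identity.
\end{theorem}

To prove Theorem \ref{th.A}, we attach a few handles to a large cover of the unit normal bundle of a closed geodesic. Away from the handles, the resulting $k$-surface is very thin. Its small radius of curvature is close to a sum of Green's functions of a periodic elliptic operator $L$ on the plane, and its energy density is essentially the $(1-p)$-th power of this sum. Moving the handles, we measure $L^{1-p}$ integrals of combinations of positive solutions of $Lu=0$. These integrals determine $L$, whose coefficients are the entries of $R$.

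To prove Theorem \ref{th.B}, we compare the derivative of the conjugacy of the geodesic flows with the identification of Jacobi fields given by the hypothesis. We show that they agree up to sign, so that the conjugacy preserves the fibres of the sphere bundle.

\subsection{Background and future directions}
\subsubsection{Lengths and areas}
In dimension $3$, the marked length spectrum conjecture is open. It holds when one metric is hyperbolic, by Hamenst\"adt \cite{Ham}, and when the metrics are close, by Guillarmou--Lefeuvre \cite{GL}. For manifolds with boundary, the recovery of a metric from areas of minimal surfaces is studied in \cite{ABN,ALLS,CLLT}.

\subsubsection{Sources of the method}
The degeneration of $k$-surfaces to tubes is due to Labourie \cite{Lab97}, and we rely on Smith's solution of the asymptotic Plateau problem \cite{Sm1,Sm2}. The passage from integrals to a point map in \S\ref{ss.proofA} follows the equimeasurability theorem of Plotkin and Rudin \cite{Rud}. Lemma \ref{l.nodal} is of Rad\'o--Kneser--Choquet type (compare \cite{AN}). Lemma \ref{l.graph} combines the classical relation between temporal distance and symplectic area \cite{Ham,Liv} with Minty's change of coordinates, as used in optimal transport \cite{MPW}. Under a bunching condition, conjugacies of contact Anosov flows were shown to be differentiable in \cite{GRH}.

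\subsubsection{The remaining cases}\label{sss.questions}
The exponents $0$ and $1$ are those for which $w\mapsto w^{1-p}$ is affine, and our argument needs its nonlinearity. For $p=1$ we only recover the marked length spectrum (Remark \ref{r.p1}).

\begin{question}
Does Theorem \ref{th.main} hold for $p=0$ or $p=1$? Does it hold for the quasi-Fuchsian part of the spectrum?
\end{question}

\section{Asymptotic Plateau problems and tubes with handles}

\subsection{Setting and known results}
An \emph{asymptotic Plateau problem} is a connected surface $Y$ with a local homeomorphism $\phi:Y\to\CP$. A \emph{solution} is an immersion of $Y$ in $(\tilde X,h)$ as a $k$-surface whose Gauss lift to the sphere bundle is complete, and whose normal ray at $y$ ends at $\phi(y)$. If $\phi$ covers the complement of two points, we instead call solution the corresponding cover of the unit normal bundle of the geodesic joining them. This is a \emph{tube}. In $\Hyp$ we always take the extrinsic curvature to be $1/2$. We use the following facts.

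\begin{enumerate}
\item[(P1)] If $\phi$ covers the complement of at most two points, no $k$-surface solves the problem. Otherwise exactly one does \cite[Theorem 1.2.2]{Sm1}.
\item[(P2)] A sequence of pointed solutions with bounded base points has a subsequence whose Gauss lifts converge, in the smooth Cheeger--Gromov sense, to a tube or to the complete Gauss lift of a $k$-surface \cite{Lab97}.
\item[(P3)] The map sending the solution of a pointed problem in $\Hyp$ to the solution of the same problem in $(\tilde X,h)$ is a homeomorphism for this topology, tubes included \cite[Theorem 1.1.1 and \S4.6]{Sm1}.
\item[(P4)] For a solution in $\Hyp$, let $g_\infty:=\mathrm I+2\,\II+\mathrm{III}$. Let $g_{KP}(y)$ be the infimum of the Poincar\'e metrics at $y$ of the \emph{round disks} of $Y$, that is, the open sets mapped homeomorphically by $\phi$ onto round disks. Then $g_{KP}\leq g_\infty\leq Cg_{KP}$, with $C$ universal.
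\end{enumerate}

The metric $g_\infty(y)$ is the pull-back by $\phi$ of the visual metric seen from the image of $y$. It is comparable to the metric $\mathrm I+\mathrm{III}$ of the Gauss lift. The lower bound in (P4) is \cite[Theorem 1.2.2]{Sm2}. For the upper bound, maximize the ratio of $g_\infty$ to the Poincar\'e metric of a relatively compact round disk. By Epstein's formulas \cite{Eps}, at the maximum the surface is at least as curved as the equidistant surface over that disk which has the same ratio. The curvature of the latter tends to $1$ as the ratio tends to infinity, so the ratio is bounded.

\subsection{Attaching handles}
Fix a primitive $\gamma\in\Pi$, with fixed points $0$ and $\infty$. Let $\Lambda\subset\C$ be the lattice of translations which cover powers of $\gamma$ under $\exp:\C\to\C^*$. Then $\exp$ defines a $\Lambda$-invariant $\Pi$-structure on $\C$. Let $B$ be a small closed disk about $0$.

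By \cite{KM}, some $Y_*\in\cP$ has quasi-Fuchsian holonomy. Composing a chart of $Y_*$ with a high power of a suitable element of $\Pi$, we obtain a chart whose image contains the closure of $\CP\setminus\exp(B)$. Remove from $Y_*$ the open disk that this chart sends to $\CP\setminus\exp(B)$. The remaining surface, which we call the \emph{handle}, can be glued into $\C$ in place of $B$, and the $\Pi$-structures match along $\partial B$.

For $Z\subset\Lambda$, let $Y_Z$ be obtained from $\C$ by replacing each $B+z$, $z\in Z$, with a handle. If $Z$ is non-empty and $N\Lambda$-invariant, then $Y_Z/N\Lambda\in\cP$.

If $Z\neq\emptyset$, the holonomy of $Y_Z$ is non-elementary, so (P1) applies to its developing map. By uniqueness, the solution descends to a $k$-surface $S_Z$ in $(X,h)$, parametrized by $Y_Z$. We let $S_\emptyset$ be the tube about the axis of $\gamma$, parametrized by $\C$.

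\begin{lemma}[Continuity]\label{l.cont}
Suppose that $Z_n\to Z$ in $\{0,1\}^\Lambda$. Then the Gauss lifts of $S_{Z_n}$ converge to that of $S_Z$, smoothly on compact subsets of $Y_Z$, after reparametrizations which converge locally uniformly to the identity.
\end{lemma}

\begin{proof}
We first work in $\Hyp$. Give $Y_Z$ a complete conformal metric $g_0$ which is Euclidean away from the handles and the same on each handle. We claim that $g_{KP}$ is comparable to $g_0$ on $\tilde Y_Z$, uniformly in $Z$. The upper bound is clear.

Suppose that the lower bound fails. After translating and extracting, we find sets $Z_n\to Z$, points $y_n\to y\in\tilde Y_Z$, and round disks $D_n\ni y_n$ of $\tilde Y_{Z_n}$ such that $\CP\setminus\phi(D_n)$ shrinks to a point $\xi$. Since $\exp$ is periodic, $y$ has a connected, relatively compact, open neighbourhood $V$ on which $\phi$ is not injective. For large $n$, $V$ is also a subset of $\tilde Y_{Z_n}$. The set $V\setminus\phi^{-1}(\xi)$ is connected, and its points near $y$ eventually lie in $D_n$. By uniqueness of path lifting, each of its points eventually lies in $D_n$. Thus $\phi$ is injective on this set, and hence, being a local homeomorphism, on $V$. This contradiction proves the claim.

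By (P4), the metrics of the Gauss lifts are uniformly comparable to $g_0$. Moreover, the images of two given nearby points of $\tilde Y_Z$ remain at bounded distance from each other and lie in two fixed horoballs with distinct centres, so they remain bounded. By (P2) and the Arzel\`a--Ascoli theorem, the Gauss lifts subconverge to a complete limit parametrized by $\tilde Y_Z$, with Gauss map $\phi$. By (P1), it is the solution of $(\tilde Y_Z,\phi)$.

By (P3), Cheeger--Gromov convergence also holds for $h$. The reparametrizations tend to the identity, because they fix the base point and, in the limit, commute with the local homeomorphism $\phi$.
\end{proof}

\section{Almost tubular $k$-surfaces}

In this section the metric $h$ is fixed. We write $q:=1-p$, and we denote by $j^m\rho$ the $m$-jet of a function $\rho$.

\subsection{The equation near a tube}
Let $(t,y)\in\R\times\R^2$ be Fermi coordinates about the axis of $\gamma$. Put $e:=(\cos\theta,\sin\theta)$ and $e':=\partial_\theta e$. The tube $S_\emptyset$ identifies $\C$ with the plane of coordinates $x=(t,\theta)$. It identifies $\Lambda$ with the lattice generated by $(0,2\pi)$ and $(\ell,\tau)$, and we choose $\tau\in\R$ so that these generators correspond to elements of $\Lambda$ independent of $h$.

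To a function $\rho(t,\theta)$ we associate the point $F$, the covector $\nu$ and the function $w$ given by
\[
F:=(t,y),\qquad y:=\rho e+\rho_\theta e',\qquad \nu:=e\cdot dy-\rho_t\,dt,\qquad w:=\rho+\rho_{\theta\theta}\ .
\]
The pair $(F,\nu)$ defines a local contactomorphism from the space of $1$-jets to the sphere bundle, sending the zero section to the tube. Legendrian surfaces close to the tube thus correspond to small functions $\rho$.

By Lemma \ref{l.cont}, applied to translates of the sets $Z$, the part of $S_Z$ far from the handles is given by a function $\rho_Z$. All its derivatives, and $\rho_Z$ itself, tend to $0$ as the distance to $Z$ tends to infinity, uniformly in $Z$.

Write $R_{11}:=Re\cdot e$, $R_{12}:=Re\cdot e'$ and $R_{22}:=Re'\cdot e'$, and define
\begin{align*}
L_0\rho&:=\rho_{tt}+k\rho_{\theta\theta}+R_{12}\rho_\theta+(k+R_{11})\rho\ ,\\
Lw&:=w_{tt}+kw_{\theta\theta}+(R_{12}w)_\theta+(k+R_{22})w\ .
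\end{align*}
These operators are $\Lambda$-periodic, and also $\pi$-periodic in $\theta$. The zeroth order coefficient of $L_0$ is negative. Direct computation gives
\begin{equation}\label{eq.inter}
(1+\partial_\theta^2)L_0=L(1+\partial_\theta^2),\qquad L^*=\text{the translate of $L_0$ by $(0,\pi/2)$}\ .
\end{equation}

\begin{lemma}\label{l.eq}
Consider a $k$-surface given by a function $\rho$ of small $C^2$ norm.
\begin{enumerate}
\item We have $w>0$ and $\cF(x,j^2\rho)=0$, where $\cF$ is smooth and periodic, vanishes at $\rho=0$, and has linearization $L_0$ there.
\item The function $w$ solves a homogeneous linear equation of second order, whose coefficients differ from those of $L$ by smooth periodic functions of $(x,j^4\rho)$ vanishing at $\rho=0$.
\item We have $H^pd\mathrm{Area}=\cE(\rho)\,dx$, where $\cE(\rho)=2^{-p}w^q(1+b(x,j^2\rho))$ and $b$ is smooth, periodic and vanishes at $\rho=0$.
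\end{enumerate}
\end{lemma}

\begin{proof}
We have $F_\theta=we'$ and $\rho_t=e\cdot y_t$. Let $\Gamma=(\Gamma^t,\Gamma^y)$ denote the Christoffel symbols, which vanish on the axis, and put
\[
\Xi:=y_{tt}+\Gamma^y(F_t,F_t)-\Gamma^t(F_t,F_t)y_t=y_{tt}+Ry+O(|y|^2+|y_t|^2)\ .
\]
Then $\det\mathrm I=w^2|F_t\wedge e'|^2$, and
\[
|\nu|\II_{\theta\theta}=w-w^2\nu\Gamma(e',e'),\qquad|\nu|\II_{t\theta}=-w\,\nu\Gamma(F_t,e'),\qquad|\nu|\II_{tt}=-e\cdot\Xi\ .
\]
This gives $w>0$ and (3). After division by $w$, the equation $\det\II=k\det\mathrm I$ becomes
\[
e\cdot\Xi+A(x,j^2\rho)\,w=0,\qquad A(x,0)=k\ ,
\]
which proves (1). Applying $1+\partial_\theta^2$, we obtain
\[
2e'\cdot\Xi_\theta+e\cdot\Xi_{\theta\theta}+(1+\partial_\theta^2)(Aw)=0\ .
\]
Since $y_\theta=we'$, we have $\Xi_\theta=(w_{tt}+w_tM_1+wM_0)e'$. Here $M_0$ and $M_1$ are smooth matrix functions of $(t,y,y_t)$, equal to $R$ and $0$ when $y=y_t=0$. Substitution gives (2).
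\end{proof}

\subsection{Green's functions}
Let $M$ be a smooth, $\Lambda$-periodic, second order operator on $\R^2$ with positive definite principal part. Suppose that the principal eigenvalue of $-M$ on $\R^2/\Lambda$ is positive. We use the following results of Murata--Tsuchida \cite{MT}.

Let $\cO$ be the set of covectors $\beta$ for which $Mu=0$ has a positive solution $u_\beta$ with $e^{\beta\cdot x}u_\beta$ periodic. It is a smooth closed curve of positive curvature enclosing $0$. Put $\|x\|:=\max_{\beta\in\cO}\beta\cdot x$, and let $\beta(x)$ attain the maximum. The Green's function of $-M$ satisfies
\begin{equation}\label{eq.MT}
G(x,y)=(1+o(1))\,|x-y|^{-1/2}\,u_\beta(x)\,u^*_\beta(y),\qquad\beta=\beta(x-y)\ ,
\end{equation}
as $|x-y|\to\infty$. Here $e^{-\beta\cdot y}u_\beta^*$ is positive and periodic, and $u_\beta$ and $u^*_\beta$ are continuous in $\beta$.

The hypothesis holds for $L_0$, since $L_01<0$, and hence for $L$, by \eqref{eq.inter}. From now on, $\cO$, $\|\cdot\|$, $u_\beta$ and $G$ refer to $L$.

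\begin{lemma}\label{l.sym}
We have $\cO=-\cO$. Thus $\|\cdot\|$ is a smooth, strictly convex norm, and $L_0$ has the same curve $\cO$ as $L$.
\end{lemma}

\begin{proof}
Let $\beta\in\cO$ satisfy $\beta\cdot(0,2\pi)\neq0$, and put $\rho(t,\theta):=\int_0^\pi u_\beta(t,\theta+s)\sin s\,ds>0$. Then $(1+\partial_\theta^2)\rho=u_\beta(t,\theta)+u_\beta(t,\theta+\pi)$, so that $(1+\partial_\theta^2)L_0\rho=0$ by \eqref{eq.inter}. Hence $L_0\rho$ is $2\pi$-periodic in $\theta$. But translation by $(0,2\pi)$ multiplies it by a constant other than $1$, so it vanishes. A translate of $\rho$ is then a positive solution for $L^*$ with exponent $\beta$. Since adjoint operators on the torus have the same principal eigenvalue, $-\beta\in\cO$. We conclude by continuity and \eqref{eq.inter}.
\end{proof}

Distances in the plane are now measured with $\|\cdot\|$. Let $\Omega_r$ be the set of points at distance at least $r$ from $Z$.

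Given $\eps\in(0,1/4)$, let $g$ be the Green's function of $-L_0-\eps'$ with pole $0$, where $\eps'>0$ is so small that $g\lesssim e^{-(1-\eps)\|x\|}$ for $\|x\|\geq1$. By the Harnack and Schauder estimates, $|j^2g|\lesssim g$ there. Consequently, every operator $M$ with coefficients close enough to those of $L_0$ satisfies
\begin{equation}\label{eq.barrier}
M1\leq-c\qquad\text{and}\qquad Mg\leq-cg\quad\text{for }\|x\|\geq1\ ,
\end{equation}
for some $c>0$. In particular, the maximum principle holds for $M$ and bounded functions on unbounded domains.

\subsection{One handle}
Write $\rho_0$ and $w_0$ for the functions associated to $Z=\{0\}$.

\begin{prop}\label{p.one}
Near infinity, $|j^m\rho_0|\lesssim g$ for every $m$. Moreover, after multiplying $u_\beta$ by a positive continuous function of $\beta$,
\begin{equation}\label{eq.one}
w_0(x)=(1+o(1))\,\|x\|^{-1/2}\,u_{\beta(x)}(x)\qquad\text{as }x\to\infty\ .
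\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{l.eq}(1), near infinity $\rho_0$ solves a linear equation satisfying \eqref{eq.barrier}. The maximum principle and Schauder's estimates give the first assertion.

By Lemma \ref{l.eq}(2) and Harnack's inequality, $|j^2w_0|\lesssim w_0$. Hence $Lw_0=Vw_0$ with $|V|\lesssim g$. Let $\chi$ be a cut-off function equal to $1$ near infinity, and put $f:=-L(\chi w_0)$. Then $|f|\lesssim e^{-3\|x\|/2}$. The periodic principal eigenfunction of $L$ is a positive strict supersolution, so the maximum principle gives $\chi w_0=\int G(\cdot,y)f(y)dy$.

By \eqref{eq.MT}, the ratio $G(x,y)/G(x,0)$ is $O((1+|y|)^{1/2}e^{\|y\|})$ for $|x-y|\geq1$. It tends to $u_\beta^*(y)/u_\beta^*(0)$ as $x\to\infty$ with $\beta(x)\to\beta$. The unit disk about $x$ contributes negligibly to the integral. By dominated convergence,
\[
w_0(x)=\big(a(\beta(x))+o(1)\big)\,G(x,0)\ ,
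\]
for some continuous function $a$ on $\cO$.

It remains to show that $a>0$. Let $G_1$ be the Green's function of $-L+\delta$ with pole $0$, and write $G_0:=G(\cdot,0)$. For small $\delta>0$ we have $e^{-\|x\|/4}G_0\lesssim G_1\leq G_0$. Thus, near infinity,
\[
L(G_0+G_1)=\delta G_1\geq V(G_0+G_1)\ .
\]
The periodic eigenfunction is also a strict supersolution of $L-V$ near infinity. The maximum principle now gives $w_0\gtrsim G_0+G_1$.
\end{proof}

\subsection{Several handles}
Suppose that distinct points of $Z\neq\emptyset$ are at distance at least $D$. Put
\[
\eta:=e^{-(1-2\eps)D},\qquad g_Z:=\sum_{z\in Z}g(\cdot-z),\qquad\tilde\rho_Z:=\sum_{z\in Z}\rho_0(\cdot-z),\qquad\tilde w_Z:=\sum_{z\in Z}w_0(\cdot-z)\ .
\]

\begin{prop}[Superposition]\label{p.glue}
Fix $\eps$, and then a sufficiently large $r$. For large $D$, the following hold with constants independent of $Z$ and $D$.
\begin{enumerate}
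\item On $\Omega_r$, we have $|j^2(\rho_Z-\tilde\rho_Z)|\lesssim\min(\eta,\eta^{1/2}g_Z)$.
\item The rest of $S_Z$ consists of one compact piece for each handle. Each is $O(\eta)$-close in $C^2$ to the corresponding piece of $S_{\{0\}}$.
\end{enumerate}
\end{prop}

\begin{proof}
Each summand of $\tilde\rho_Z$ solves $\cF=0$. Thus $\cF(x,j^2\tilde\rho_Z)$ and its first derivatives are bounded by a multiple of
\[
\sum_{z\neq z'}g(x-z)g(x-z')\lesssim\min(\eta,\eta^{1/2}g_Z)\ .
\]
Here we used $\|x-z\|+\|x-z'\|\geq D$. For large $r$, the difference $v:=\rho_Z-\tilde\rho_Z$ solves $Mv=-\cF(x,j^2\tilde\rho_Z)$ on $\Omega_r$, with $M$ as in \eqref{eq.barrier}. Setting $\delta:=\sup_{\partial\Omega_r}|v|$, we obtain
\begin{equation}\label{eq.outer}
|v|\lesssim\eta+\delta g_Z\qquad\text{and}\qquad|v|\lesssim(\eta^{1/2}+\delta)g_Z\ .
\end{equation}

We now estimate $\delta$ from inside a handle, say the one at $0$. Fix $r'\gg r$. The constants below do not depend on $r'$, provided that $D$ is large in terms of $r'$. By \eqref{eq.outer} and Schauder's estimates,
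\[
|j^1(\rho_Z-\rho_0)|\lesssim\delta':=\eta+\delta e^{-r'/2}\qquad\text{on the curve }\|x\|=r'\ .
\]
Let $K$ be the compact piece of $S_{\{0\}}$ bounded by this curve. By Lemma \ref{l.cont}, the corresponding piece of $S_Z$ is the normal graph over $K$ of a function $f$ which tends smoothly to $0$ as $D\to\infty$. The last estimate gives $|f|\lesssim\delta'$ on $\partial K$.

If $A$ is the shape operator of $K$ and $n$ its unit normal, the linearized $k$-surface equation is
\[
\mathrm{tr}(A^{-1}\mathrm{Hess}f)+\big(\mathrm{tr}A+\mathrm{tr}(A^{-1}R_n)\big)f=0\ .
\]
Its zeroth order coefficient is negative, because $R_n<-k$ and $k\,\mathrm{tr}A^{-1}=\mathrm{tr}A$. For large $D$, the function $f$ solves a nearby linear equation, so $|f|\lesssim\delta'$ on all of $K$. By Schauder's estimates, the derivatives of $f$ are also $O(\delta')$ on the piece bounded by $\|x\|=r+2$.

It follows that $\delta\lesssim\eta+\delta e^{-r'/2}$, and so $\delta\lesssim\eta$ if $r'$ is large. This proves (2). Assertion (1) follows from \eqref{eq.outer} and Schauder's estimates, upon replacing $r$ by $r+1$.
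\end{proof}

\begin{remark}\label{r.p1}
Together with Lemma \ref{l.eq}(3), these estimates give $\MES^1_{k,h}(Y_{N\Lambda}/N\Lambda)=\pi\ell N^2+O(1)$. The marked $1$-energy spectrum thus determines the marked length spectrum, and the rigidity theorems of \cite{Ham,GL} apply to it.
\end{remark}

\section{The marked energy spectrum}

Let $h_1$ and $h_2$ be as in Theorem \ref{th.A}, and fix a primitive $\gamma\in\Pi$. We identify the two planes by the linear map $\iota$ which matches the generators of $\Lambda$. In integrals, $dx$ denotes the form $dt\,d\theta$ of the metric concerned. The functions $u_\beta$ are normalized by \eqref{eq.one}.

\subsection{An integral identity}
Let $v_1,\dots,v_4$ be vectors of norm $1$, and write $\beta_j:=\beta(v_j)$ and $u_j:=u_{\beta_j}$. We call this quadruple \emph{admissible} if
\begin{itemize}
\item $\|v_i-v_j\|>1$ for $i\neq j$;
\item $0$ is interior to the triangle with vertices $\beta_1,\beta_2,\beta_3$; and
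\item each $\beta_j(\Lambda)$ is dense in $\R$.
\end{itemize}
If $v,v'$ have norm $1$ and $\beta(v)\cdot v'=0$, then $(v,v',-v,-v')$ satisfies the first condition, by strict convexity. Turning the third vector slightly towards the fourth gives the second. The last condition excludes only countably many directions. There are therefore five distinct vectors such that $(v_1,v_2,v_3,v_4)$ and $(v_1,v_2,v_3,v_5)$ are both admissible.

\begin{prop}\label{p.id}
The two metrics define the same norm. For every admissible quadruple, they also define the same function
\[
I(a):=\int_{\R^2}u_1u_2u_3u_4\Big(\sum_ja_ju_j\Big)^{q-4}dx,\qquad a\in(0,\infty)^4\ .
\]
\end{prop}

The integral converges, since $\min_ju_j$ decays and $\max_ju_j$ grows exponentially.

Once the norms are known to agree, we place handles as follows. Given $a$, the density of $\beta_j(\Lambda)$ provides points $z_{j,N}\in\Lambda$ such that
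\[
z_{j,N}=-Nv_j+o(\sqrt N)\qquad\text{and}\qquad e^{N+\beta_j\cdot z_{j,N}}\to a_j\ .
\]
Since the norm is smooth, $\|x-z_{j,N}\|=\beta_j\cdot(x-z_{j,N})+o(1)$ for bounded $x$. Put $\kappa_N:=N^{-1/2}e^{-N}$. By \eqref{eq.one}, for both metrics and locally uniformly in $x$,
\begin{equation}\label{eq.limit}
\kappa_N^{-1}\,w_0(x-z_{j,N})\to a_ju_j(x)\ .
\end{equation}

\subsubsection{Proof of Proposition \ref{p.id} for $p>1$}
Here $q<0$. Fix an integer $m\geq1$. Consider $mN\Lambda$-invariant sets $Z_N\neq\emptyset$ whose points are at mutual distances $\gtrsim N$, and let $W_N$ be the $p$-energy of $Y_{Z_N}/mN\Lambda$. At distance $d$ from $Z_N$ we have $g_{Z_N}\lesssim e^{3\eps d}\tilde w_{Z_N}$, and $d\lesssim N$. For small $\eps$, Proposition \ref{p.glue} therefore gives $w_{Z_N}/\tilde w_{Z_N}\to1$ uniformly on $\Omega_r$. Points at bounded distance from the handles contribute $O(1)$ to $W_N$, and $b$ tends to $0$ far from them. Hence
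\begin{equation}\label{eq.W}
W_N\sim2^{-p}\int_{\Omega_r/mN\Lambda}\tilde w_{Z_N}^{\,q}\,dx\ .
\end{equation}

First take $m=1$ and a finite set $F\subset\R^2/\Lambda$. Obtain $Z_N$ by rounding the points of $NF$ to $\Lambda$. By \eqref{eq.one} and \eqref{eq.W},
\[
N^{-1}\log W_N\to|q|\max_x\mathrm{dist}(x,F)\ .
\]
This maximum is thus the same for the two norms. By approximation, the same is true for every non-empty closed set $F$. Let $B_1$ and $B_2$ be the open unit balls of the two norms, and take for $F$ the complement of a small multiple of $B_1$. We find that a translate of $B_2$ lies in $B_1$. Both sets are convex and symmetric, so $B_2\subset B_1$. Exchanging the metrics, we see that the norms agree.

Now fix an admissible quadruple and $a$. We have $\min_j\beta_j\cdot x\leq-2c\|x\|$ for some $c>0$. By Taylor's formula, there is $\delta\in(0,1)$ such that
\begin{equation}\label{eq.dom}
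\min_j\|x-z_{j,N}\|\leq N+O(1)-c\|x\|\qquad\text{for }\|x\|\leq\delta N\ .
\end{equation}
Choose $m$ so that the ball of radius $3$ embeds in $\R^2/m\Lambda$. Let $F$ be a finite $\delta/4$-dense subset of the complement of the closed unit ball in this torus. Let $Z_N$ consist, modulo $mN\Lambda$, of the four points $z_{j,N}$ and the rounded points of $NF$.

For large $N$, every point of $\R^2/mN\Lambda$ outside the ball of radius $\delta N$ lies within $(1-\delta/2)N$ of $Z_N$. These points contribute $o(\kappa_N^q)$ to \eqref{eq.W}. Inside that ball, \eqref{eq.dom} gives $\tilde w_{Z_N}^{\,q}\lesssim\kappa_N^qe^{-c|q|\|x\|}$. On compact sets, all handles other than the four are negligible. By \eqref{eq.limit} and dominated convergence,
\[
2^p\kappa_N^{-q}W_N\to\int_{\R^2}\Big(\sum_ja_ju_j\Big)^qdx\ .
\]
This integral is therefore the same for both metrics. Differentiating once in each $a_j$ gives a non-zero multiple of $I(a)$.\qed

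\subsubsection{Proof of Proposition \ref{p.id} for $0<p<1$}
Here $0<q<1$, and the energy concentrates near the handles. We cancel their contribution by inclusion and exclusion.

For $Z$ finite and well separated, let $E(Z)$ be the $p$-energy of $S_Z$, and put $E(\emptyset):=0$. By Lemma \ref{l.cont}, Proposition \ref{p.glue} and dominated convergence, $E(Z)$ is the limit of the energies of $Y_{Z+n\Lambda}/n\Lambda$. It is thus the same for both metrics.

Let $z_1,\dots,z_m\in\Lambda$, with $m\in\{2,4\}$, be at mutual distances at least $D$. Write $\rho_j:=\rho_0(\cdot-z_j)$ and $w_j:=w_0(\cdot-z_j)$. For small functions $\rho,\rho'$ with $w,w'\geq0$, we have
\begin{equation}\label{eq.holder}
|\cE(\rho)-\cE(\rho')|\lesssim|w-w'|^q+|j^2(\rho-\rho')|\ .
\end{equation}
We apply Proposition \ref{p.glue} to each set $Z_J:=\{z_j\mid j\in J\}$, where $J\subset\{1,\dots,m\}$. The ball of radius $r$ about $z_j$ contributes to $E(Z_J)$ a fixed constant plus $O(\eta)$ if $j\in J$, and $O(\eta^q)$ otherwise. The constants cancel in the alternating sum, and we obtain
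\begin{equation}\label{eq.IE}
\sum_J(-1)^{|J|}E(Z_J)=\int_{\Omega_r}\Theta\,dx+O(D^2\eta^q),\qquad\Theta:=\sum_J(-1)^{|J|}\cE\Big(\sum_{j\in J}\rho_j\Big)\ .
\end{equation}
Take $\eps<1-q$, so that $g=o(w_0^q)$ at infinity. Pairing $J$ with $J\cup\{j\}$ and using \eqref{eq.holder}, we get
\begin{equation}\label{eq.min}
|\Theta|\lesssim\min_jw_j^q\ .
\end{equation}

First let $m=2$ and $D=\|z_1-z_2\|$. By concavity,
\[
w_1^q+w_2^q-(w_1+w_2)^q\geq(2-2^q)\min(w_1,w_2)^q\ .
\]
For large $r$ the function $b$ is small, and the same pairing shows that $-\Theta$ is comparable to $\min(w_1,w_2)^q$ for large $D$. By \eqref{eq.one}, the integral of this function is $e^{-(q/2+o(1))D}$. It dominates the error in \eqref{eq.IE}, since $\eps<1/4$. The spectrum thus determines $\|z\|$ up to a factor $1+o(1)$ as $z\to\infty$ in $\Lambda$, so the norms agree.

Now let $m=4$ and $z_j=z_{j,N}$. By admissibility, we may take $D=(1+c)N$ with $c>0$. For small $\eps$, the error in \eqref{eq.IE} is then $o(\kappa_N^q)$. Moreover, for some $c'>0$,
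\[
\max_j\|x-z_j\|\geq\max_j\beta_j\cdot(x-z_j)\geq N-O(1)+c'\|x\|\ .
\]
By \eqref{eq.limit}, \eqref{eq.min} and dominated convergence, the integral
\[
\int_{\R^2}\sum_J(-1)^{|J|}\Big(\sum_{j\in J}a_ju_j\Big)^qdx=q(q-1)(q-2)(q-3)\int_{\prod_j(0,a_j)}I(a')\,da'
\]
is the same for both metrics. Since $I$ is continuous, the result follows.\qed

\subsection{Nodal domains}

\begin{lemma}\label{l.nodal}
Let $\beta_1,\dots,\beta_m\in\cO$ be distinct. A non-trivial combination $f=\sum c_ju_{\beta_j}$ vanishes at each point to order at most $m/2$.
\end{lemma}

\begin{proof}
We may assume that every $c_j$ is non-zero. For large $C$, the function $f$ has the sign of $c_j$ on the unbounded convex set
\[
\Sigma_j:=\{x\mid\beta_j\cdot x\leq\beta_l\cdot x-C\text{ for all }l\neq j\}\ .
\]
The complement of these sets lies in finitely many strips.

Suppose that a nodal domain meets no $\Sigma_j$. The function $f/\sum u_{\beta_j}$ is bounded, and solves a uniformly elliptic equation with bounded coefficients and no zeroth order term. Its absolute value on that domain, extended by $0$, is a subsolution $v$. Every point is within a uniform distance of a unit disk on which $v$ vanishes. The weak Harnack inequality, applied to $\sup v-v$, gives $v\leq(1-\delta)\sup v$ for some $\delta>0$, which is absurd.

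There are thus at most $m$ nodal domains, all unbounded. At a zero of order $n$, the sign of $f$ alternates along $2n$ short rays \cite{HW}. If two of these rays lay in the same nodal domain, they would form part of a Jordan curve enclosing a bounded nodal domain of the opposite sign. Hence $2n\leq m$.
\end{proof}

\subsection{Proof of Theorem \ref{th.A}}\label{ss.proofA}
Choose $v_1,\dots,v_5$ as above. Superscripts indicate the metric.

The map $P^i:=[u^i_1:u^i_2:u^i_3]$ sends $\R^2$ to the open triangle. It is an immersion, by Lemma \ref{l.nodal} with $m=3$. It is proper, since $\log(u_j^i/u_l^i)=(\beta_l-\beta_j)\cdot x+O(1)$. It is therefore a diffeomorphism. By the same estimate, the diffeomorphism $T:=(P^2)^{-1}\circ P^1$ is at bounded distance from $\iota$.

Put $U^i:=u_1^i+\dots+u_4^i$. Let $\mu^i$ be the image of the finite measure $u^i_1u^i_2u^i_3u^i_4(U^i)^{q-4}dx$ under the map $(u_j^i/U^i)_{j\leq4}$, which properly embeds $\R^2$ in the open tetrahedron. Then
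\[
I(a)=\int\langle a,y\rangle^{q-4}d\mu^i(y)\ .
\]
The Taylor coefficients of $I$ at $(1,1,1,1)$ are non-zero multiples of the moments of $\mu^i$. By Proposition \ref{p.id}, $\mu^1=\mu^2$. Comparing first the supports and then the densities, we find a smooth function $\sigma>0$ such that
\begin{equation}\label{eq.T}
u^2_j\circ T=\sigma u^1_j\qquad\text{and}\qquad\sigma^q|\det dT|=1\ ,
\end{equation}
for $j\leq4$. Since $T$ and $\sigma$ depend only on the first three functions, the second admissible quadruple gives \eqref{eq.T} for $j=5$ also.

By Lemma \ref{l.nodal} with $m=5$, the $2$-jets of $u^1_1,\dots,u^1_5$ are independent at every point, and so span a hyperplane in the space of $2$-jets. The two operators
\[
L^1\qquad\text{and}\qquad f\mapsto\big(L^2((\sigma f)\circ T^{-1})\big)\circ T
\]
annihilate these five functions, and are therefore pointwise proportional.

Comparing symbols, we see that $T$ is a conformal diffeomorphism of the plane with metric $k\,dt^2+d\theta^2$. It is thus a similarity, and its linear part is $\iota$. Since $\iota$ fixes $(0,2\pi)$ and preserves the half-plane $t>0$, it is the identity. Hence $\ell$ and $\tau$ agree, and $T$ is a translation. By \eqref{eq.T}, $\sigma=1$. So $L^2$ is a translate of $L^1$, and the functions $R_{22}(t,\theta)$ differ by the same translation. After a change of origin and of frame, the matrices $R(t)$ coincide.\qed

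\section{Rigidity of the marked Jacobi operators}

Let $h_1$ and $h_2$ be as in Theorem \ref{th.B}. If $h_1$ has constant curvature, then $h_2$ has the same constant curvature, by density of closed geodesics, and Mostow's theorem applies. We henceforth assume that $h_1$ does not have constant curvature.

We denote both geodesic flows by $\varphi_t$. The marked length spectra agree. By Liv\v sic's theorem \cite{Livsic}, there is a H\"older conjugacy $\Phi:S_{h_1}X\to S_{h_2}X$ whose lift preserves the endpoints of geodesics. It is unique up to composition with some $\varphi_s$.

\subsection{Matching the Jacobi operators}
The hypothesis allows a different change of origin on each closed geodesic. We first show that a single one suffices. For a unit vector $v$, let $\mathcal R(v)$ be the curve $t\mapsto R_{\varphi_tv}$, read in a parallel oriented frame, modulo $\mathrm{SO}(2)$. We give these curves the topology of locally uniform convergence.

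\begin{lemma}\label{l.shift}
There is a unique choice of $\Phi$ such that $\mathcal R\circ\Phi=\mathcal R$. It satisfies $\Phi(-v)=-\Phi(v)$.
\end{lemma}

\begin{proof}
Fix a closed orbit $c_0$, and put $K:=\mathcal R(c_0)=\mathcal R(\Phi c_0)$. The invariant open set $V:=\{v\mid\mathcal R(v)\notin K\}$ is non-empty. Otherwise $\mathrm{Ric}(v,v)$ would be invariant under some $\varphi_s$ with $s>0$, hence constant by mixing, and $h_1$ would have constant curvature. Thus $V$ is dense.

Let $v,v'\in V$ be homoclinic to $c_0$. By shadowing, there are points $v_n\to v$ of period $T_n$, and times $t_n\to\infty$, such that $T_n\geq3t_n$ and $\varphi_{t_n}v_n\to v'$. We may arrange that $\varphi_tv_n$ approaches $c_0$ as $n$ and the distance from $t$ to $A_n:=\{0,t_n\}+T_n\mathbb Z$ tend to infinity.

By hypothesis, $\mathcal R(\Phi\varphi_{s_n}v_n)=\mathcal R(v_n)$ for some $s_n$. Since $v,v'\in V$, both $s_n$ and $s_n+t_n$ stay at bounded distance from $A_n$. Hence $s_n$ is bounded modulo $T_n$. In the limit, we find $s$ such that $\mathcal R\circ\Phi\circ\varphi_s$ and $\mathcal R$ agree at both $v$ and $v'$.

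The condition at $v$ determines $s$. Otherwise $\mathcal R(v)$ would be periodic and asymptotic to $K$, and would lie in $K$. Thus $s$ does not depend on $v'$, and existence and uniqueness follow by density of homoclinic points. The last assertion follows from uniqueness, applied to $v\mapsto-\Phi(-v)$.
\end{proof}

\begin{lemma}\label{l.O}
There is a continuous family of oriented isometries $O_v:v^\perp\to\Phi(v)^\perp$, parallel along the flow, which conjugates the Jacobi operators. It satisfies $O_{-v}=\pm O_v$.
\end{lemma}

\begin{proof}
The oriented isometries $v^\perp\to\Phi(v)^\perp$ form a H\"older circle bundle, on which the flow acts by parallel transport. Since the angles $\tau$ agree, the holonomy of every closed orbit is trivial. By Liv\v sic's argument, a parallel section along a dense orbit extends to a continuous invariant section $O$.

Consider the set of $v$ for which $R_{\varphi_tv}$ is non-scalar for some $t$. It is open, invariant and non-empty, hence dense. On it, Lemma \ref{l.shift} gives a rotation whose composition with $O_v$ conjugates the Jacobi operators along the whole orbit. This rotation is unique up to sign. Modulo sign it is continuous and invariant, hence constant, and we absorb it into $O$. The same uniqueness gives $O_{-v}=\pm O_v$. Both properties extend by continuity.
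\end{proof}

Let $E^s\oplus E^u$ be the splitting of the normal Jacobi fields along a geodesic into stable and unstable ones, and let $\omega$ be the Wronskian. The map $O$ sends Jacobi fields to Jacobi fields, and preserves $E^s$, $E^u$ and $\omega$.

\subsection{The graph of the conjugacy}
Let $\cG_i$ be the manifold of oriented geodesics of $(\tilde X,h_i)$. Its tangent spaces are the spaces $E^s\oplus E^u$, and $\omega$ is its symplectic form. The quadratic form $Q_i(J^s+J^u):=\omega(J^u,J^s)$ has signature $(2,2)$, and is $\alpha$-H\"older on $\cG_i$ for some $\alpha\in(0,1)$.

\begin{lemma}\label{l.graph}
The graph $\cG$ of the homeomorphism $\cG_1\to\cG_2$ induced by $\Phi$ is a $C^1$ submanifold of $\cG_1\times\cG_2$. The form $Q:=Q_1-Q_2$ vanishes on its tangent spaces.
\end{lemma}

\begin{proof}
We work in relatively compact charts. Two nearby geodesics $c,c'$ are opposite vertices of a quadrilateral with stable and unstable sides. Its lift along strong stable and unstable leaves fails to close by a time $\Delta(c,c')$, and $\Phi$ preserves $\Delta$. The contact form vanishes on strong leaves, so, by Stokes' theorem, $\Delta$ is the symplectic area of the quadrilateral.

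By H\"older continuity of the splitting, the sides may be taken of length $O(|c'-c|)$, and within $O(|c'-c|^{1+\alpha})$ of those of the parallelogram spanned by the two components of $c'-c$. With a suitable sign convention,
\[
\Delta(c,c')=Q_{i,c}(c'-c)+O(|c'-c|^{2+\alpha})\ .
\]
It follows that $Q_z(z'-z)=O(|z'-z|^{2+\alpha})$ for $z,z'\in\cG$.

Fix $z\in\cG$, and choose affine coordinates $(a,b)\in\R^4\times\R^4$ centred at $z$ in which $Q_z=|a|^2-|b|^2$. For $z',z''\in\cG$ within $r$ of $z$,
\[
\big||a'-a''|^2-|b'-b''|^2\big|\lesssim r^\alpha|z'-z''|^2\ .
\]
Near $z$, the projection of $\cG$ to the coordinate $a$ is thus bi-Lipschitz. By invariance of domain, $\cG$ is locally a graph $b=F(a)$. Polarization gives
\[
\langle F(a),F(a')\rangle=\langle a,a'\rangle+O(r^{2+\alpha})\qquad\text{for }|a|,|a'|\leq r\ .
\]
Let $A_r$ be the linear map which agrees with $F$ on $r$ times the standard basis. Then $A_r^TA_r=1+O(r^\alpha)$, and $A_r^TF(a)=a+O(r^{1+\alpha})$ for $|a|\leq r$. Hence $F(a)=A_ra+O(r^{1+\alpha})$ there, and $|A_r-A_{r/2}|\lesssim r^\alpha$. Summing over dyadic scales, we obtain an orthogonal matrix $A$ with $F(a)=Aa+O(|a|^{1+\alpha})$. The estimate is locally uniform in $z$, so the tangent spaces vary continuously.
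\end{proof}

\subsection{Proof of Theorem \ref{th.B}}
For $v\in S_{h_1}X$, let $\mathsf T_v$ be the tangent space of $\cG$ over the geodesic of $v$. Let $U$ be the set of $v$ for which $\mathsf T_v$ is a graph over the first factor. This set is open, and invariant under the flow and under $v\mapsto-v$. It is dense, by Sard's theorem applied to the $C^1$ homeomorphism $\cG\to\cG_1$.

Over $U$, the map $\cG_1\to\cG_2$ is $C^1$. Its derivative $d\Phi$ carries $Q_1$ to $Q_2$ and preserves $E^s$ and $E^u$. Write $O^{-1}d\Phi=C^s\oplus C^u$. These endomorphisms are continuous on $U$, commute with the flow, and satisfy
\begin{equation}\label{eq.dual}
\omega(C^uJ^u,C^sJ^s)=\omega(J^u,J^s)\ .
\end{equation}
By transitivity, the eigenvalues of $C^u$ are constant. We distinguish three cases.

\subsubsection{Distinct real eigenvalues}
Let $c$ be one of them. For every $v\in S_{h_1}X$, put
\[
l_v:=\{J\in E^u_v\mid(J,cOJ)\in\mathsf T_v\}\ .
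\]
This is a line for $v\in U$, so it is non-zero for all $v$, by continuity of $\mathsf T$. Also by continuity, each $\mathsf T_v$ is the sum of a stable plane and an unstable plane.

Suppose that $l_v=E^u_v$. Then the unstable plane is the graph of $cO$. Since $Q$ vanishes on $\mathsf T_v$, the stable plane is the graph of $c^{-1}O$. Hence $v\in U$ and $C^u_v=c$, which is impossible.

Thus $l$ is a continuous line field in $E^u\simeq v^\perp$ over the whole of $S_{h_1}X$. Restricted to a fibre, it is a line field on the $2$-sphere. This case therefore does not occur.

\subsubsection{Non-real eigenvalues}
Here $C^u$ defines a continuous, flow-invariant conformal structure on $E^u$ over $U$. Butler \cite[Theorem 1.1]{But} proved that a closed, negatively curved manifold of dimension at least $3$ has constant curvature if, on each closed orbit, all unstable eigenvalues have the same modulus. So some closed orbit $c_0$ has unstable eigenvalues of distinct moduli.

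In a neighbourhood of $c_0$, the bundle $E^u$ has a strictly invariant cone field. The conformal distortion of the flow on $E^u$ therefore grows exponentially along orbit segments in this neighbourhood. Take $v,v'\in U$ homoclinic to $c_0$, and let $v_n$ and $t_n$ be as in the proof of Lemma \ref{l.shift}. The segment from $v_n$ to $\varphi_{t_n}v_n$ leaves the neighbourhood only during a bounded time at each end, so its distortion tends to infinity. However, its endpoints converge in $U$, so its distortion is bounded. This case does not occur either.

\subsubsection{A double eigenvalue}
Write $C^u=c(1+n)$ with $n^2=0$. Identify $E^s_v$ and $E^u_v$ with $v^\perp$ by evaluation at time $0$. Up to sign, $\omega$ pairs them through a positive definite matrix $M$, the difference of the two Riccati solutions. By \eqref{eq.dual},
\[
C^s=c^{-1}(1-M^{-1}n^TM)\ .
\]
Time reversal exchanges $E^s_v$ and $E^u_{-v}$. Lemmas \ref{l.shift} and \ref{l.O} thus give $C^u_{-v}=\pm C^s_v$. Since $c$ is real, the sign is positive, $c=\pm1$, and $n_{-v}=-M^{-1}n_v^TM$. In particular, $n_{-v}$ is conjugate to $n_v$ by an endomorphism of $v^\perp$ of positive determinant.

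Where $n_v\neq0$, the quadratic form $J\mapsto\det(J,n_vJ)$ on the oriented plane $v^\perp$ is semi-definite and non-zero. By transitivity, its sign does not depend on $v$. But $v$ and $-v$ induce opposite orientations on $v^\perp$, so the signs at $v$ and $-v$ are opposite. It follows that $n=0$.

\subsubsection{Conclusion}
We have shown that $d\Phi=cO$ over $U$, with $c=\pm1$. By continuity, $\mathsf T_v$ is the graph of $cO$ for every $v$, so $U=S_{h_1}X$. The conjugacy $\Phi$ is therefore continuously differentiable along the strong stable, strong unstable and flow directions. It is thus $C^1$, with derivative $cO$ on $E^s\oplus E^u$.

Vertical vectors correspond to Jacobi fields which vanish at time $0$, and $O$ preserves these. Hence the lift of $\Phi$ sends fibres into fibres, and covers a $\Pi$-equivariant surjection $\psi:(\tilde X,h_1)\to(\tilde X,h_2)$. The map $\psi$ sends unit speed geodesics to unit speed geodesics, so it preserves distances. By the Myers--Steenrod theorem, it is a smooth isometry. By equivariance, it descends to an isometry homotopic to the identity. This proves Theorem \ref{th.B}, and with it Theorem \ref{th.main}.\qed

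\begin{thebibliography}{99}

\bibitem{AN} G. Alessandrini, V. Nesi, \emph{Univalent $\sigma$-harmonic mappings}, Arch. Ration. Mech. Anal. 158 (2001).

\bibitem{ABN} S. Alexakis, T. Balehowsky, A. Nachman, \emph{Determining a Riemannian metric from minimal areas}, Adv. Math. 366 (2020).

\bibitem{ALLS} S. Alvarez, T. Lefeuvre, B. Lowe, G. Smith, \emph{Foliated Plateau problems, surface Radon transforms, and boundary area rigidity in dimension three}, arXiv:2609.29470.

\bibitem{ALS1} S. Alvarez, B. Lowe, G. Smith, \emph{Foliated Plateau problems and asymptotic counting of surface subgroups}, arXiv:2212.13604.

\bibitem{ALS2} S. Alvarez, B. Lowe, G. Smith, \emph{Rigidity of the hyperbolic marked energy spectrum and entropy for $k$-surfaces}, arXiv, December 2024.

\bibitem{BK} K. Burns, A. Katok, \emph{Manifolds with non-positive curvature}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem{But} C. Butler, \emph{Rigidity of equality of Lyapunov exponents for geodesic flows}, J. Differential Geom. 109 (2018).

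\bibitem{CMN} D. Calegari, F. C. Marques, A. Neves, \emph{Counting minimal surfaces in negatively curved $3$-manifolds}, Duke Math. J. 171 (2022).

\bibitem{CLLT} C. C\^arstea, M. Lassas, T. Liimatainen, L. Tzou, \emph{Recovering a Riemannian manifold from minimal surface areas}, arXiv:2610.13405.

\bibitem{Eps} C. L. Epstein, \emph{Envelopes of horospheres and Weingarten surfaces in hyperbolic $3$-space}, preprint (1984).

\bibitem{GRH} A. Gogolev, F. Rodriguez Hertz, \emph{Smooth rigidity for higher-dimensional contact Anosov flows}, Ukrainian Math. J. 75 (2024).

\bibitem{GL} C. Guillarmou, T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019).

\bibitem{Ham} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. 9 (1999).

\bibitem{HW} P. Hartman, A. Wintner, \emph{On the local behavior of solutions of non-parabolic partial differential equations}, Amer. J. Math. 75 (1953).

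\bibitem{KM} J. Kahn, V. Markovi\'c, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem{Lab97} F. Labourie, \emph{Probl\`emes de Monge--Amp\`ere, courbes holomorphes et laminations}, Geom. Funct. Anal. 7 (1997).

\bibitem{Lab00} F. Labourie, \emph{Un lemme de Morse pour les surfaces convexes}, Invent. Math. 141 (2000).

\bibitem{Liv} C. Liverani, \emph{On contact Anosov flows}, Ann. of Math. 159 (2004).

\bibitem{Livsic} A. N. Liv\v sic, \emph{Cohomology of dynamical systems}, Math. USSR Izv. 6 (1972).

\bibitem{MPW} R. McCann, B. Pass, M. Warren, \emph{Rectifiability of optimal transportation plans}, Canad. J. Math. 64 (2012).

\bibitem{MT} M. Murata, T. Tsuchida, \emph{Asymptotics of Green functions and Martin boundaries for elliptic operators with periodic coefficients}, J. Differential Equations 195 (2003).

\bibitem{Rud} W. Rudin, \emph{$L^p$-isometries and equimeasurability}, Indiana Univ. Math. J. 25 (1976).

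\bibitem{Sm1} G. Smith, \emph{On the asymptotic Plateau problem in Cartan--Hadamard manifolds}, arXiv:2107.14670.

\bibitem{Sm2} G. Smith, \emph{M\"obius structures, hyperbolic ends and $k$-surfaces in hyperbolic space}, arXiv:2104.03181.

\end{thebibliography}

\end{document}
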